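\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{remark}{section}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[H\"older and gradient estimates for Hessian equations]{H\"older and gradient estimates for augmented Hessian equations under natural structure conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the H\"older estimate and Harnack inequality of Krylov and Safonov to $k$-Hessian equations with bounded measurable coefficients, for every $k$, and more generally to Hessian equations on any cone of Caffarelli--Nirenberg--Spruck type. These equations are not uniformly elliptic, and their supersolutions satisfy no weak Harnack inequality. The H\"older estimate allows quadratic growth in the gradient and holds up to the boundary for nonlinear oblique conditions. We deduce interior and global gradient estimates for augmented Hessian equations under natural growth, with no condition on the derivatives of the lower order terms. This settles the case $2\le k\le n/2$ left open by Jiang and Trudinger and gives classical existence theorems.
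\end{abstract}

\maketitle

\section{Introduction}\label{S1}

The first order theory of uniformly elliptic equations in non-divergence form rests on two estimates. The H\"older estimate of Krylov and Safonov \cite{KS} requires no continuity of the coefficients. The gradient estimate of Ladyzhenskaya and Ural'tseva \cite{LU,GT} allows the lower order terms their natural, quadratic growth in the gradient. Both hold up to the boundary for oblique conditions \cite{LT}. In this paper we prove both estimates for Hessian equations of the type introduced in \cite{CNS}, where uniform ellipticity is absent.

For the $k$-Hessian operator with constant coefficients, H\"older, Harnack and gradient estimates are due to Trudinger \cite{Tr}, Trudinger and Wang \cite{TW}, Chou and Wang \cite{CW} and Labutin \cite{Lab}, and gradient potential estimates were recently obtained in \cite{He,LMZ}. These works use the divergence structure or the translation invariance of the operator, and neither survives measurable coefficients. For augmented Hessian equations, Jiang and Trudinger \cite{JT1} reached the natural growth conditions when $k>n/2$, where admissible functions are already H\"older continuous. In \cite[Section 4.4]{JT1} they asked for interior and global gradient estimates under natural conditions when $2\le k\le n/2$, for both oblique and Dirichlet problems.

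We consider equations of the form
\begin{equation}\label{eq}
\mathcal F[u]:=F\big[\sigma^\top(D^2u-A(\cdot,u,Du))\,\sigma\big]=B(\cdot,u,Du)\quad\text{in }\Omega,
\end{equation}
together with Dirichlet conditions or oblique conditions
\begin{equation}\label{bc}
\mathcal G[u]:=G(\cdot,u,Du)=0\quad\text{on }\partial\Omega .
\end{equation}
Here $\Omega\subset\R^n$, $n\ge2$, is a bounded domain, $A$ takes values in the space $\mathbb S^n$ of symmetric matrices, and $\sigma=\sigma(\cdot,u,Du)$ is an invertible matrix. The equations of \cite{JT1} have $\sigma=I$. If $F$ is the trace, the principal part of \eqref{eq} is $a^{ij}D_{ij}u$ with $\{a^{ij}\}=\sigma\sigma^\top$. We write $|r|$ for the operator norm of a matrix, and $\lambda_1(r)\ge\dots\ge\lambda_n(r)$ for the eigenvalues of $r\in\mathbb S^n$.

The function $F$ is defined on an open convex cone $\Gamma\ne\mathbb S^n$ which contains the positive definite matrices and is invariant under orthogonal conjugation. Of the conditions in \cite{JT1} we need only the following two, whose labels we keep.
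\begin{itemize}
\item[{\bf F2}:] $F$ is concave in $\Gamma$.
\item[{\bf F4}:] $F(tr)\to\infty$ as $t\to\infty$, for each $r\in\Gamma$.
\end{itemize}
A function $u\in C^2(\Omega)$ is admissible if the argument of $F$ in \eqref{eq} lies in $\Gamma$. The main examples are $F_k=S_k^{1/k}$ and $F_{k,l}=(S_k/S_l)^{1/(k-l)}$, $0\le l<k\le n$, on the cone $\Gamma_k=\{S_1,\dots,S_k>0\}$, where $S_k$ is the $k$-th elementary symmetric function of the eigenvalues and $S_0=1$. Our natural structure conditions are
\begin{equation}\label{nat}
|\sigma|,\ |\sigma^{-1}|\le\mu,\qquad |A|\le\mu(1+|p|^2),\qquad B\le F\big(\mu(1+|p|^2)I\big),
\end{equation}
for $x\in\Omega$, $|z|\le M_0$, $p\in\R^n$, where $M_0\ge\sup|u|$ and $\mu\ge1$ are constants. If $F$ is homogeneous of degree one, the last condition says $B\le O(|p|^2)$.

The H\"older estimate holds in a larger class, in which no convexity remains. For $1\le k\le n$ and $\Lambda\ge1$, define
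\[
\M^+(r)=\lambda_n(r)+\Lambda\lambda_k(r),\qquad \M^-(r)=\lambda_k(r)+\Lambda\lambda_n(r).
\]
We show in Lemma \ref{cone} that under F2, F4 and \eqref{nat} each admissible solution of \eqref{eq} satisfies
\begin{equation}\label{class}
\M^+(D^2u)\ge-\mu_0-\mu_1|Du|^2,\qquad \M^-(D^2u)\le\mu_0+\mu_1|Du|^2,
\end{equation}
for suitable $k$, $\Lambda$ and constants $\mu_0,\mu_1\ge0$. For $k=1$ these are, up to the values of the constants, the Pucci inequalities of the Krylov--Safonov theory. The following is our main result.

\begin{Theorem}\label{T1}
Let $1\le k\le n$ and let $u\in C^0(B_R)$ be a bounded viscosity solution of \eqref{class} in a ball $B_R$. Put $\Theta=\osc_{B_R}u+\mu_0R^2$. Then for $0<\rho\le R$,
\begin{equation}\label{holder}
\osc_{B_\rho}u\le Ce^{C\mu_1\Theta}\Big(\frac\rho R\Big)^\alpha\Theta .
\end{equation}
If also $\mu_1=0$ and $u\le0$, then
\begin{equation}\label{harnack}
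\sup_{B_{R/8}}(-u)\le C\Big(\inf_{B_{R/8}}(-u)+\mu_0R^2\Big).
\end{equation}
The constants $\alpha\in(0,1)$ and $C$ depend only on $n$ and $\Lambda$.
\end{Theorem}

The version for oblique boundary conditions is Theorem \ref{Tb}. For the $k$-Hessian operator the right hand side may be measured in $L^n$, as in the linear theory.

\begin{Theorem}\label{T2}
Let $u\in C^2(B_R)$ be bounded and satisfy
\[
\sigma^\top D^2u\,\sigma\in\overline\Gamma_k,\qquad F_k[\sigma^\top D^2u\,\sigma]\le f\quad\text{in }B_R,
\]
where $f\in L^n(B_R)$ and $\sigma$ is any matrix function with $|\sigma|,|\sigma^{-1}|\le\mu$. Then \eqref{holder} holds, and so does \eqref{harnack} if $u\le0$, with $\mu_1=0$ and with $\mu_0R^2$ replaced by $R\|f\|_{L^n(B_R)}$. The constants depend only on $n$ and $\mu$.
\end{Theorem}

\begin{remark}\label{R1}
For $1<k<n$, neither inequality in \eqref{class} is sufficient by itself. With $\mu_0=\mu_1=0$, the first is satisfied by $\log|x|$, and the second by every function of $x_1$. In particular supersolutions obey no weak Harnack inequality. Every convex function of $x_1$ satisfies both inequalities, so the sign condition in \eqref{harnack} cannot be reversed. Examples in Section \ref{S42} show that the quadratic growth and the exponent $n$ are optimal.
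\end{remark}

For the gradient estimate we need some continuity of $\sigma$ and $G$, but none of $A$ or $B$. In the same range of the variables we assume, for some $\gamma\in(0,1]$,
\begin{equation}\label{sig}
|\sigma(x,z,p)-\sigma(\tilde x,\tilde z,\tilde p)|\le\mu\Big(|x-\tilde x|+|z-\tilde z|+\frac{|p-\tilde p|}{|p|+|\tilde p|}\Big)^\gamma,
\end{equation}
where $0/0=0$. With $\nu$ the unit inner normal, we assume that $G$ is $C^1$ in $p$ and
\begin{equation}\label{G}
\begin{gathered}
G_p\cdot\nu\ge1/\mu,\qquad |G_p|\le\mu,\qquad |G(x,z,0)|\le\mu,\\
|G(x,z,p)-G(\tilde x,\tilde z,p)|\le\mu(1+|p|)(|x-\tilde x|+|z-\tilde z|)^\gamma .
\end{gathered}
\end{equation}
This covers all linear and quasilinear oblique conditions with H\"older coefficients, as well as the capillarity condition.

\begin{Theorem}\label{T3}
Let $u\in C^2(\Omega)$ be an admissible solution of \eqref{eq} with $|u|\le M_0$, and assume F2, F4, \eqref{nat} and \eqref{sig}. Let $y\in\overline\Omega$, $0<R\le1$, and suppose that one of the following holds:
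\begin{itemize}
\item[(i):] $B_R(y)\subset\Omega$;
\item[(ii):] $\partial\Omega\in C^2$, $u\in C^1(\overline\Omega\cap B_R(y))$, and \eqref{bc} holds on $\partial\Omega\cap B_R(y)$ with $G$ satisfying \eqref{G};
\item[(iii):] $\partial\Omega\in C^2$, $u\in C^1(\overline\Omega\cap B_R(y))$, and $|Du|\le\mu$ on $\partial\Omega\cap B_R(y)$.
\end{itemize}
Then
\[
|Du(y)|\le C/R,
\]
where $C$ depends only on $n,\Gamma,\mu,\gamma,M_0$ and, in cases {\rm(ii)} and {\rm(iii)}, on $\Omega$.
\end{Theorem}

Theorem \ref{T3} answers the question of Jiang and Trudinger for all operators satisfying F2 and F4, in particular for $F_k$ and $F_{k,l}$. The estimate in \cite[Theorem 1.3]{JT1} assumes growth conditions on the first derivatives of $A$ and $B$. It also assumes either that $A$ is uniformly regular, or that $A=o(|p|^2)$ and the boundary condition is of Neumann type. None of this is needed here, nor is the convexity of $\Omega$ used in \cite{JT1} for $k>n/2$. For $F_k$ with $A=0$ and $\sigma=I$, oblique and contact angle conditions were treated in \cite{W}, and interior estimates with gradient growth in $B$ were proved in \cite{LMZ}.

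Together with the second derivative estimate of \cite{JT1}, we obtain the following existence theorem. Its terminology is recalled in Section \ref{S41}.

\begin{Theorem}\label{T4}
Let $F=F_{k,l}$, $0\le l<k\le n$, $k\ge2$, $\sigma=I$, and $G=\beta(x)\cdot p-\varphi(x,z)$ with $\beta\cdot\nu>0$. Let $\partial\Omega,A,B,\beta,\varphi$ be smooth, $A$ strictly regular, $B>0$, and $D_pB=0$ if $l>0$. Assume that $A_z,B_z,\varphi_z\ge0$, with one of them everywhere positive (definite). Assume that \eqref{eq}--\eqref{bc} has an admissible subsolution $\underline u$ and a supersolution $\overline u$ in $C^\infty(\overline\Omega)$, and that $\partial\Omega$ is uniformly $(\Gamma_k,A,G)$-convex with respect to $[\underline u,\overline u]$. If $A,B=O(|p|^2)$ uniformly for bounded $z$, then \eqref{eq}--\eqref{bc} has a unique admissible solution $u\in C^\infty(\overline\Omega)$.
\end{Theorem}

The proof of Theorem \ref{T1} replaces Lebesgue measure by rectifiable sets of dimension
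\[
m=n-k+1 .
\]
The set where a supersolution is touched from below by paraboloids may be Lebesgue null, but it always contains an $m$-rectifiable piece of positive measure. A subsolution obeys the weak Harnack inequality on each $m$-plane. By averaging over positions and scales we show that on each such piece there is a point near which the subsolution grows slowly. Iteration then produces a point where both functions are controlled. This statement, Lemma \ref{meet}, takes the place of the weak Harnack inequality.

Section \ref{S2} contains the proofs of Theorems \ref{T1} and \ref{T2} and the boundary H\"older estimate. In Section \ref{S3} we prove Theorem \ref{T3} by the two-point method of Ishii and Lions \cite{IL}. In Section \ref{S4} we prove Theorem \ref{T4} and its Dirichlet counterpart, and give examples.

\section{H\"older estimates}\label{S2}

Balls are open, and are centred at the origin unless a centre is shown. Differential inequalities are understood in the viscosity sense \cite{CIL}. The operators $\M^\pm$ are non-decreasing and positively homogeneous, and $\M^\pm(r+tI)=\M^\pm(r)+(1+\Lambda)t$. We write $\M^\pm_\Lambda$ when $\Lambda$ varies.

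\subsection{Structure inequalities}

The class \eqref{class} is stable under linear changes of variables.

\begin{Lemma}\label{lin}
Let $|\sigma|,|\sigma^{-1}|\le\mu$, $\Lambda'=\mu^4\Lambda$ and $t\ge0$. If $\pm\M^\pm_\Lambda(r)\ge-t$, then $\pm\M^\pm_{\Lambda'}(\sigma^\top r\sigma)\ge-(1+\Lambda')\mu^2t$.
\end{Lemma}

\begin{proof}
By the min-max principle, $\lambda_i(\sigma^\top r\sigma)=\theta_i\lambda_i(r)$ with $\mu^{-2}\le\theta_i\le\mu^2$. The inequality $\M^+\ge0$ means that $\lambda_k\ge0$ and $-\lambda_n\le\Lambda\lambda_k$. The inequality $\M^-\le0$ means that $\lambda_n\le0$ and $\lambda_k\le-\Lambda\lambda_n$. This proves the case $t=0$. In general we apply that case to $r\pm tI$.
\end{proof}

Let $\tilde\Gamma\subset\R^n$ be the open, convex, symmetric cone formed by the diagonals of the diagonal matrices in $\Gamma$. The integer $k$ in the next lemma is equivalent to the index of partial uniform ellipticity of Yuan \cite{Y}.

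\begin{Lemma}\label{cone}
There are $k$ and $\Lambda$, depending on $\Gamma$, such that
\begin{equation}\label{type}
\{\M^->0\}\subset\Gamma\subset\{\M^+>0\}.
\end{equation}
If F2, F4 and \eqref{nat} hold, each admissible solution of \eqref{eq} with $|u|\le M_0$ satisfies
\begin{equation}\label{dist}
\dist(\sigma^\top D^2u\,\sigma,\partial\Gamma)\le 2\mu^3(1+|Du|^2).
\end{equation}
In turn, \eqref{dist} implies \eqref{class}, with constants depending only on $\Gamma$ and $\mu$.
\end{Lemma}

\begin{proof}
Let $\mathbf 1_j=(1,\dots,1,0,\dots,0)$, with $j$ ones, and let $k$ be the least index with $\mathbf 1_k\in\tilde\Gamma$. Since $0\notin\tilde\Gamma$, we have $1\le k\le n$. Choose $\Lambda\ge n$ so large that the point of $\R^n$ obtained by replacing the zeros of $\mathbf 1_k$ by $-1/\Lambda$ is in $\tilde\Gamma$. If $\M^-(r)>0$, then $\lambda_k>0$ and $\lambda(r)$ dominates $\lambda_k$ times this point. Hence $r\in\Gamma$.

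Since $\mathbf 1_{k-1}\notin\tilde\Gamma$, there is a vector $a$ with $a\cdot\lambda>0$ on $\tilde\Gamma$ and $a\cdot\mathbf 1_{k-1}\le0$. Its components are nonnegative, so the first $k-1$ vanish. Averaging over permutations of the others gives $\lambda_k+\dots+\lambda_n>0$ on $\Gamma$. Hence $\lambda_k>0$ and $\M^+>0$ on $\Gamma$.

For $r\in\Gamma$ and $t>0$, the concave function $s\mapsto F(tI+sr)$ is at least $\frac12F(2tI)+\frac12F(2sr)$. It therefore tends to infinity and is strictly increasing, so $F(tI+r)>F(tI)$. Consequently, if $r\in\Gamma$ and $F(r)\le F(tI)$, then $r-tI\notin\Gamma$ and $\dist(r,\partial\Gamma)\le t$. This gives \eqref{dist}. Finally $\M^-\le0\le\M^+$ on $\partial\Gamma$ by \eqref{type}, and \eqref{class} follows from Lemma \ref{lin}.
\end{proof}

\subsection{Subsolutions and supersolutions}

In this and the next subsection, constants depend only on $n$ and $\Lambda$ unless we say otherwise. We call an upper semicontinuous function $u:B_8\to[-\infty,0]$ a \emph{normalised subsolution} if $\M^+(D^2u)\ge0$ and $\max_{\overline B_1}u\ge-1$. We call a lower semicontinuous function $w:B_8\to[0,\infty]$ a \emph{normalised supersolution} if $\M^-(D^2w)\le0$ and $\min_{\overline B_1}w\le1$. The inequalities are tested at points where the function is finite.

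\begin{Lemma}\label{plane}
Let $u$ be a normalised subsolution. Then
\begin{equation}\label{growth}
\sup_{B_\rho(y)}u\ge-C\rho^{-\Lambda}\qquad\text{for }|y|\le2,\ 0<\rho\le1,
\end{equation}
and for every $m$-dimensional subspace $P$,
\begin{equation}\label{log}
\int_{P\cap B_1}\log^+|u|\,d\mathcal H^m\le C .
\end{equation}
\end{Lemma}

\begin{proof}
Fix $x^0\in\overline B_1$ with $u(x^0)\ge-1$. Suppose that $u\le-N<-1$ in $B_\rho(y)$, and put
\[
\psi=N(\rho/2)^\Lambda\big(4^{-\Lambda}-|x-y|^{-\Lambda}\big).
\]
The eigenvalues of $D^2\psi$ are $c,\dots,c,-(\Lambda+1)c$ with $c>0$, so $\M^+(D^2\psi)<0$. Hence $u\le\psi$ in the annulus $\rho/2\le|x-y|\le4$. Since $\rho\le|x^0-y|\le3$, we obtain $N\le C\rho^{-\Lambda}$, which proves \eqref{growth}.

Write $x=(x',x'')\in P\times P^\perp$, so that $x''\in\R^{k-1}$. We claim that
\begin{equation}\label{nonpolar}
\sup_{P\cap B_3}u\ge-C .
\end{equation}
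This is trivial for $k=1$. Let $k\ge2$, suppose that $u\le-N<0$ on $P\cap B_3$, and put
\[
q=\big(|x'|^2+(1+|x''|)^2\big)^{1/2},\qquad \psi=N(3^{-\Lambda}-q^{-\Lambda}).
\]
Let $c=N\Lambda q^{-\Lambda-2}$. Off $P$, the eigenvalues of $D^2\psi$ are $c(1+|x''|)/|x''|$ with multiplicity $k-2$, $c$ with multiplicity $m$, and $-(\Lambda+1)c$. Thus $\lambda_k\le c$ and $\M^+(D^2\psi)<0$. We have $u\le\psi$ on $\{q=3\}$ and on $P\cap\{q\le3\}$, hence throughout $\{q\le3\}$. Since $q(x^0)\le2$, this gives $N\le C$ and proves \eqref{nonpolar}.

Next we restrict $u$ to $P$, by the standard argument used in \cite{HL}. Suppose that $u|_P-\phi$ has a strict finite local maximum at a point, with $\phi\in C^2(P)$. Then $u-\phi(x')-j|x''|^2$ has local maxima converging to that point as $j\to\infty$. For large $j$, the eigenvalues $\lambda_k$ and $\lambda_n$ of the Hessian of $\phi(x')+j|x''|^2$ are the largest and smallest eigenvalues of $D^2\phi$. Hence $v=-u|_P$ satisfies
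\[
\lambda_{\max}(D^2v)+\Lambda\lambda_{\min}(D^2v)\le0\quad\text{in }P\cap B_8 .
\]
So $v$ is a nonnegative supersolution of Pucci's minimal equation with ellipticity constants $1$ and $m\Lambda$. The weak Harnack inequality \cite[Theorem 4.8]{CC}, which extends to lower semicontinuous $v$ by truncation and inf-convolution, gives
\[
\mathcal H^m\big(B_3\cap P\cap\{v>t\}\big)\le Ct^{-\epsilon}\Big(\inf_{P\cap B_3}v\Big)^\epsilon\qquad(t>0)
\]
for some $\epsilon>0$. Together with \eqref{nonpolar}, this proves \eqref{log}.
\end{proof}

We call $(Z,E)$ an \emph{$m$-piece} if $Z\in C^1(\R^m;\R^n)$, $E\subset\R^m$ is compact with positive measure, $DZ$ has rank $m$ on $E$, and $Z(E)\subset B_2$. For a subsolution $u$ we put
\[
s(x,\rho)=\sup_{B_\rho(x)}u,\qquad \omega(x,\rho)=s(x,9\rho)-s(x,\rho).
\]
The next lemma is the central step. The function $u$ cannot be restricted to $Z(E)$ as a subsolution, so we use \eqref{log} on the tangent planes and average.

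\begin{Lemma}\label{slow}
Let $u$ be a normalised subsolution, $(Z,E)$ an $m$-piece and $0<\rho_0<1/2$. Then $\omega(y,\rho)<1/4$ for some $y\in Z(E)$ and $0<\rho<\rho_0$.
\end{Lemma}

\begin{proof}
Suppose that $\omega\ge1/4$ on $Z(E)\times(0,\rho_0)$. By \eqref{growth}, $\log\omega(Z(\cdot),\rho)$ is a bounded Borel function on $E$ for each such $\rho$. Let $H(\rho)$ be its mean value, so that $H\ge-\log4$. For an integer $J$ to be chosen, put
\[
Q(y,\rho)=\sum_{j=1}^J\omega(y,9^{-j}\rho)=s(y,\rho)-s(y,9^{-J}\rho).
\]
Choose $\ell>1$ larger than $|DZ|$ on the unit neighbourhood of $E$.

Let $\xi,\eta\in E$ with $|\xi-\eta|<\rho/\ell$, and put $x=Z(\xi)$, $y=Z(\eta)$. Then $|x-y|<\rho$. The function
\[
\tilde u(z)=\frac{u(x+\rho z)-s(x,9\rho)}{\omega(x,\rho)},\qquad z\in B_8,
\]
is a normalised subsolution. Since $s(y,\rho)\le s(x,9\rho)$, we have
\begin{equation}\label{Q1}
\frac{Q(y,\rho)}{\omega(x,\rho)}\le-\sup\Big\{\tilde u(z):\Big|z-\frac{y-x}\rho\Big|<9^{-J}\Big\}.
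\end{equation}
By \eqref{growth}, the right hand side is at most a constant $C_J\ge1$ independent of $\rho,\xi,\eta$. Moreover, for $\rho$ sufficiently small depending on $J$ and $Z$,
\[
|y-x-DZ(\xi)(\eta-\xi)|<9^{-J}\rho ,
\]
so that \eqref{Q1} is also at most $|\tilde u(DZ(\xi)(\eta-\xi)/\rho)|$.

We now apply \eqref{log} to $\tilde u$, with $P$ the range of $DZ(\xi)$. The Jacobian of $Z$ has a positive lower bound on $E$. Writing $V_\rho(\xi)$ for the ball in $\R^m$ with centre $\xi$ and radius $\rho/\ell$, we obtain
\begin{equation}\label{Q2}
\frac1{|V_\rho|}\int_{E\cap V_\rho(\xi)}\big[\log Q(Z(\eta),\rho)-\log\omega(Z(\xi),\rho)\big]\,d\eta\le C_1 .
\end{equation}
Here $C_1$ depends on $n,\Lambda,Z,E$, but not on $J$, $\rho$ or $\xi$.

Put
\[
\vartheta_\rho(\xi)=\frac{|E\cap V_\rho(\xi)|}{|V_\rho|}\le1,\qquad T_\rho(\xi)=\log\frac{Q(Z(\xi),\rho)}{\omega(Z(\xi),\rho)} .
\]
Integrate \eqref{Q2} over $\xi\in E$. Since the relation $|\xi-\eta|<\rho/\ell$ is symmetric, Fubini's theorem gives $\int_E\vartheta_\rho T_\rho\le C_1|E|$. Also $T_\rho\le\log C_J$, by \eqref{Q1} with $\eta=\xi$, and $\vartheta_\rho\to1$ almost everywhere in $E$ as $\rho\to0$. Hence for all sufficiently small $\rho$,
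\[
\int_ET_\rho\le C_1|E|+\log C_J\int_E(1-\vartheta_\rho)\le(C_1+1)|E| .
\]
The arithmetic-geometric mean inequality now yields
\[
\frac1J\sum_{j=1}^JH(9^{-j}\rho)\le\frac1{|E|}\int_E\log\frac{Q(Z(\xi),\rho)}J\,d\xi\le H(\rho)+C_1+1-\log J .
\]
Fix $J$ with $\log J\ge C_1+2$. Then for every sufficiently small $\rho$ there is $\rho'<\rho$ with $H(\rho')\le H(\rho)-1$. This contradicts the lower bound for $H$.
\end{proof}

For supersolutions we use contact with paraboloids, as in \cite{Sav}, but we estimate the rank of the contact map instead of its Jacobian.

\begin{Lemma}\label{contact}
Let $w$ be a normalised supersolution. Then there is an $m$-piece $(Z,E)$ such that every $y\in Z(E)$ satisfies
\begin{equation}\label{touch}
|y|^2+w(y)<7/2,\qquad w(x)\ge w(y)-5|x-y|\quad\text{for }x\in\overline B_2 .
\end{equation}
\end{Lemma}

\begin{proof}
Consider the convex function
\[
g(p)=\max_{x\in\overline B_2}\{p\cdot x-w(x)-|x|^2\}.
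\]
Let $|p|<1/2$. Since $g(p)\ge-|p|-2$, each maximiser $y$ satisfies $|y|^2+w(y)\le2+3|p|$, and \eqref{touch} follows. Each maximiser is a subgradient of $g$ at $p$, so $y=Dg(p)$ wherever $g$ is differentiable.

By Aleksandrov's theorem, $g$ is twice differentiable at almost every $p_0\in B_{1/2}$. At such a point put $y=Dg(p_0)$ and $H_\epsilon=D^2g(p_0)+\epsilon I$, $\epsilon>0$. For $p$ near $p_0$,
\[
g(p)\le g(p_0)+y\cdot(p-p_0)+\tfrac12H_\epsilon(p-p_0)\cdot(p-p_0).
\]
For $x$ near $y$, take $p=p_0+H_\epsilon^{-1}(x-y)$ in the inequality $w(x)+|x|^2\ge p\cdot x-g(p)$. This gives
\[
w(x)+|x|^2\ge p_0\cdot x-g(p_0)+\tfrac12H_\epsilon^{-1}(x-y)\cdot(x-y),
\]
with equality at $x=y$. Hence $\M^-(H_\epsilon^{-1}-2I)\le0$, and so $\lambda_k(H_\epsilon^{-1})\le2+2\Lambda$. Letting $\epsilon\to0$, we see that the kernel of $D^2g(p_0)$ has dimension at most $k-1$. Thus $D^2g$ has rank at least $m$ almost everywhere in $B_{1/2}$.

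The map $Dg$ is approximately differentiable almost everywhere, with approximate derivative $D^2g$. By the Lusin property of such maps \cite[3.1.8, 3.1.16]{Fed}, there are $\tilde Z\in C^1(\R^n;\R^n)$ and a Borel set $S\subset B_{1/2}$ of positive measure on which $\tilde Z=Dg$ and $D\tilde Z=D^2g$. After reducing $S$, we may assume that $m$ fixed columns of $D\tilde Z$ are linearly independent on $S$. By Fubini's theorem, some translate of the corresponding coordinate $m$-plane meets $S$ in a set of positive $m$-dimensional measure. Let $Z$ be the restriction of $\tilde Z$ to this plane, and $E$ a compact subset of the intersection with positive measure.
\end{proof}

\subsection{Interior estimates}

For $w\in C^2(U)$, put
\[
\mathcal N(w;U)=\Big(\int_{U\cap\{\M^-(D^2w)>0\}}\big(\lambda_1\cdots\lambda_k(D^2w)\big)^{n/k}\,dx\Big)^{1/n}.
\]
This quantity is used only for Theorem \ref{T2}. We call $u,w\in C^0(B_8)$ a \emph{$\delta$-pair} if
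\begin{gather}
u\le0\le w,\qquad \sup_{B_1}u\ge-1,\qquad \inf_{B_1}w\le1,\label{p1}\\
\M^+(D^2u)\ge-\delta(1+|Du|^2),\qquad \M^-(D^2w)\le\delta(1+|Dw|^2).\label{p2}
\end{gather}
In place of the second inequality in \eqref{p2}, we also allow $w\in C^2(B_8)$ with $\mathcal N(w;B_8)\le\delta$.

\begin{Lemma}\label{meet}
There are constants $\delta\in(0,1)$ and $C_0\ge1$, depending only on $n$ and $\Lambda$, such that every $\delta$-pair satisfies $w-u\le C_0$ at some point of $\overline B_2$.
\end{Lemma}

\begin{proof}
\emph{Step 1.} We claim that there are $\delta$ and $C_1$ such that, for every $\delta$-pair, some ball $B_{8\rho}(y)\subset B_2$ satisfies
\begin{equation}\label{step}
\begin{aligned}
\sup_{B_{8\rho}(y)}u-\sup_{B_\rho(y)}u&\le\tfrac12, &\qquad \sup_{B_{8\rho}(y)}u&\ge-C_1,\\
\inf_{B_\rho(y)}w-\inf_{B_{8\rho}(y)}w&\le\tfrac12, & \inf_{B_{8\rho}(y)}w&\le C_1 .
\end{aligned}
\end{equation}
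Otherwise, for each $i$ there is a $(1/i)$-pair $u_i,w_i$ for which no ball satisfies \eqref{step} with $C_1=i$. By the compactness theorem for $\Gamma$-convergence \cite[Theorem 8.5]{DM}, we may pass to a subsequence and find a lower semicontinuous $w$ with the following two properties: $\liminf w_i(x_i)\ge w(x)$ whenever $x_i\to x\in B_8$, and for each $x$ there is a sequence $x_i\to x$ with $w_i(x_i)\to w(x)$. We may assume that $-u_i$ converges to $-u$ in the same sense.

These limits are the half-relaxed limits. By the stability of viscosity inequalities \cite[Section 6]{CIL}, $u$ is a normalised subsolution, and $w$ is a normalised supersolution if infinitely many $w_i$ satisfy \eqref{p2}.

The same conclusion holds if $\mathcal N(w_i;B_8)\to0$. If not, there is a quadratic $\phi$ with $\M^-(D^2\phi)>0$ such that $w-\phi$ has a strict finite local minimum. Then there is $\epsilon>0$ such that, for large $i$ and all $|p|<\epsilon$, the function $w_i-\phi-p\cdot x$ has a local minimum in $B_8$. At these minima $D^2w_i\ge D^2\phi$. Hence $\M^-(D^2w_i)>0$, $\lambda_k(D^2w_i)\ge\lambda_k(D^2\phi)>0$, and
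\[
0\le\det D^2(w_i-\phi)\le C_\phi\big(\lambda_1\cdots\lambda_k(D^2w_i)\big)^{n/k}.
\]
The area formula gives $|B_\epsilon|\le C_\phi\,\mathcal N(w_i;B_8)^n$, which is false for large $i$.

Apply Lemma \ref{contact} to $w$, and then Lemma \ref{slow} to $u$ and the resulting $m$-piece. We obtain a point $y$ satisfying \eqref{touch} and a radius $\rho<1/100$ with $\omega(y,\rho)<1/4$. Then $B_{9\rho}(y)\subset B_2$, and
\begin{align*}
\limsup_i\sup_{B_{8\rho}(y)}u_i&\le s(y,9\rho), &\liminf_i\sup_{B_\rho(y)}u_i&\ge s(y,\rho)>-\infty,\\
\liminf_i\inf_{B_{8\rho}(y)}w_i&\ge w(y)-40\rho, &\limsup_i\inf_{B_\rho(y)}w_i&\le w(y)<4 .
\end{align*}
So this ball satisfies \eqref{step} for $u_i,w_i$ and $C_1=i$ when $i$ is large. This contradiction proves the claim.

\emph{Step 2.} If \eqref{step} holds, then
\[
2\Big(u(y+\rho x)-\sup_{B_{8\rho}(y)}u\Big),\qquad 2\Big(w(y+\rho x)-\inf_{B_{8\rho}(y)}w\Big)
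\]
is again a $\delta$-pair. Indeed $\rho\le1/4$, the constant terms in \eqref{p2} are multiplied by $2\rho^2$, the coefficients of the quadratic terms by $1/2$, and the bound for $\mathcal N$ by $2\rho$. By iteration we obtain balls $B_8=B^0\supset B^1\supset\cdots$, with $B^1\subset B_2$ and radii tending to zero, such that
\[
\sup_{B^{j+1}}u\ge-C_1\sum_{i=0}^j2^{-i},\qquad \inf_{B^{j+1}}w\le C_1\sum_{i=0}^j2^{-i}.
\]
At the common point of their closures, $w-u\le4C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume that $\mu_0>0$. Put $\mathcal O(\rho)=\osc_{B_\rho}u+\mu_0\rho^2/\delta$. For $8\rho\le R$, let $\eta=\mathcal O(8\rho)-\mathcal O(\rho)>0$. If $\mu_1\eta\le\delta$, then
\begin{equation}\label{pair}
\eta^{-1}\Big(u(\rho x)-\sup_{B_{8\rho}}u\Big),\qquad \eta^{-1}\Big(u(\rho x)-\inf_{B_{8\rho}}u\Big)
\end{equation}
is a $\delta$-pair, whose difference is the constant $\eta^{-1}\osc_{B_{8\rho}}u$. Lemma \ref{meet} gives $\mathcal O(8\rho)\le(C_0+2)\eta$. Define $\alpha$ by $8^{-\alpha}=1-(C_0+2)^{-1}$. We have shown that
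\begin{equation}\label{alt}
\text{either}\quad \mathcal O(\rho)\le8^{-\alpha}\mathcal O(8\rho)\quad\text{or}\quad \mu_1\big(\mathcal O(8\rho)-\mathcal O(\rho)\big)>\delta .
\end{equation}
Along the radii $8^{-j}R$, the second alternative occurs at most $\mu_1\mathcal O(R)/\delta$ times. This proves \eqref{holder}.

For \eqref{harnack}, take $R=8$, put $v=-u$, and normalise so that $\inf_{B_1}v+\mu_0\le1$. Then $\frac1{33}\{u+\frac12\mu_0(|x|^2-64)\}$ is a normalised subsolution. By \eqref{growth},
\begin{equation}\label{low}
\inf_{B_\rho(y)}v\le C\rho^{-\Lambda}\qquad\text{for }|y|\le2,\ \rho\le1 .
\end{equation}
Let $y$ maximise $(2-|x|)^\Lambda v(x)$ over $\overline B_2$, and put $d=2-|y|$. It suffices to bound $d^\Lambda v(y)$, and we may assume that $d>0$ and $v(y)\ge1$. In $B_{d/2}(y)$ we have $0\le v\le2^\Lambda v(y)$. By \eqref{holder}, $v\ge v(y)/2$ in $B_{cd}(y)$ for a small constant $c$. Then \eqref{low} gives $d^\Lambda v(y)\le C$.
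\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $\Lambda_0=2^{n+1}$ and $\Lambda=\mu^4\Lambda_0$. Since $\mathbf 1_k\in\tilde\Gamma_k$ and $\mathbf 1_{k-1}\notin\tilde\Gamma_k$, the proof of Lemma \ref{cone} shows that $\M^+_{\Lambda_0}\ge0$ on $\overline\Gamma_k$. Hence $\M^+_\Lambda(D^2u)\ge0$ by Lemma \ref{lin}.

At a point where $\M^-_\Lambda(D^2u)>0$, the matrix $r=\sigma^\top D^2u\,\sigma$ satisfies $\M^-_{\Lambda_0}(r)>0$, again by Lemma \ref{lin}. Each negative term of $S_k(r)$ then has modulus at most $\lambda_1\cdots\lambda_k(r)/\Lambda_0$, so that $S_k(r)\ge\frac12\lambda_1\cdots\lambda_k(r)$. Therefore $\mathcal N(u;B_R)\le C\|f\|_{L^n(B_R)}$.

We now repeat the preceding proof with $\mathcal O(\rho)=\osc_{B_\rho}u+\rho N/\delta$, where $N>\mathcal N(u;B_R)$. The second function in \eqref{pair} has $\mathcal N\le\rho N/\eta\le\delta$, so the first alternative in \eqref{alt} always holds. For the Harnack inequality we normalise by $\inf_{B_1}v+N\le1$, and $u$ is itself a normalised subsolution.
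\end{proof}

\subsection{Boundary estimates}

Write $\R^n_+=\{x_n\ge0\}$, $B_\rho^+=B_\rho\cap\R^n_+$, $x=(x',x_n)$ and $D'=(D_1,\dots,D_{n-1})$. In the next theorem the boundary condition enters only through an inequality, so it may be nonlinear and discontinuous.

\begin{Theorem}\label{Tb}
Let $y\in\R^n_+$ and $u\in C^1(B_2(y)\cap\R^n_+)$, with $|u|\le M_0$. Suppose that, in $\{x_n>0\}$, $u$ is of class $C^2$ and satisfies \eqref{class} with $\mu_0=\mu_1=\mu\ge1$, and that
\begin{equation}\label{obl}
|D_nu|\le\mu(1+|D'u|)\quad\text{on }\{x_n=0\}.
\end{equation}
Then $[u]_{\alpha;B_1(y)\cap\R^n_+}\le C$, where $\alpha\in(0,1)$ depends on $n,\Lambda,\mu$, and $C$ depends also on $M_0$.
\end{Theorem}

\begin{proof}
We first prove a boundary version of Lemma \ref{meet}. Put $K=22\mu$. Let $v,w\in C^1(B_K^+)$ satisfy \eqref{p1} on half balls and \eqref{p2} in $\{x_n>0\}$, with $v$ in place of $u$ and $\delta'$ in place of $\delta$. Assume that
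\[
D_nv\ge-\mu|D'v|-1,\qquad D_nw\le\mu|D'w|+1\qquad\text{on }\{x_n=0\}.
\]
We claim that, if $\delta'=\delta'(n,\Lambda,\mu)$ is small, then $w-v\le C(n,\Lambda,\mu)$ somewhere in $B_K^+$.

For $x\in B_8$ define, with $b\in\R^{n-1}$,
\begin{align*}
V(x)&=\max_{|b|\le\mu}v(x'+|x_n|b,|x_n|)+2|x_n|-16,\\
W(x)&=\min_{|b|\le\mu}w(x'+|x_n|b,|x_n|)-2|x_n|+16 .
\end{align*}
Choosing $b$ parallel to $D'v(x',0)$, with $|b|=\mu$, we find
\[
V(x',x_n)\ge V(x',0)+|x_n|+o(|x_n|).
\]
So no $C^2$ function touches $V$ from above at a point of $\{x_n=0\}$. Likewise, none touches $W$ from below there. On each side of this hyperplane, up to an affine function, $V$ is a maximum of linear transforms of $v$ and $W$ is a minimum of linear transforms of $w$. By Lemma \ref{lin}, $V/17$ and $W/17$ form a $\delta$-pair for $\Lambda'=(8\mu)^4\Lambda$, provided $\delta'$ is small. Here and below, $\delta$ and $C_0$ are the constants of Lemma \ref{meet} for $\Lambda'$.

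That lemma gives $x^*\in\overline B_2$ with $V(x^*)\ge-C_1$ and $W(x^*)\le C_1$, where $C_1=17C_0$. Put $h=|x_n^*|$. The disc
\[
\Delta=\{(x',h):|x'-x^{*\prime}|\le\mu h\}
\]
contains a point where $v\ge-C_1$ and a point where $w\le C_1$. If $h=0$ these points coincide, and the claim follows. If $h>0$, the affine map
\[
z\mapsto(x^{*\prime}+\mu hz',\ h+hz_n/8)
\]
takes $B_8$ into $B_K\cap\{x_n>0\}$, and the image of $\overline B_1$ contains $\Delta$. By Lemma \ref{lin}, and since $h\le2$, the compositions of $v/C_1$ and $w/C_1$ with this map form a $\delta$-pair for $\Lambda'$ if $\delta'$ is small. A second application of Lemma \ref{meet} proves the claim.

Now take as origin any point of $\{x_n=0\}\cap B_{3/2}(y)$, and put
\[
\mathcal O(\rho)=\osc_{B_\rho^+}u+\mu\rho/\delta',\qquad \eta=\mathcal O(K\rho)-\mathcal O(\rho),\qquad K\rho\le1/2 .
\]
If $\mu\eta\le\delta'$, the claim applies to the functions \eqref{pair}, with $B_{K\rho}^+$ in place of $B_{8\rho}$, and gives $\mathcal O(K\rho)\le C\eta$. Arguing as after \eqref{alt}, we obtain $\osc_{B_\rho^+}u\le C\rho^\alpha$ for $\rho\le1/2$. We decrease $\alpha$, if necessary, so that it does not exceed the exponent in Theorem \ref{T1}.

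Finally let $x\in B_1(y)$ with $0<x_n=d\le1/4$. For $\rho\le d$, Theorem \ref{T1} gives
\[
\osc_{B_\rho(x)}u\le C(\rho/d)^\alpha\Big(\osc_{B_{2d}^+(x',0)}u+d^2\Big)\le C\rho^\alpha .
\]
For $d<\rho\le1/4$ we use $B_\rho(x)\cap\R^n_+\subset B^+_{2\rho}(x',0)$. For $x_n>1/4$, Theorem \ref{T1} applies directly.
\end{proof}

\section{Gradient estimates}\label{S3}

We never differentiate the equation, and we use it only through \eqref{dist}. The two-point method is that of \cite{IL}. It was combined with a reflection, as below, by Liu, Ma and Zang \cite{LMZ} for the homogeneous $k$-Hessian equation. Interior Lipschitz estimates for truncated Laplacians and related operators are given in \cite{IntLip}. Here the H\"older estimate absorbs the quadratic terms, and the boundary condition is handled by first doubling only the tangential variables.

\subsection{A matrix inequality}

\begin{Lemma}\label{matrix}
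Let $\kappa,\epsilon>0$, let $e$ be a unit vector, and let $X,Y\in\mathbb S^n$ lie within distance $\epsilon$ of $\partial\Gamma$. Suppose that
\begin{equation}\label{XY}
X\xi\cdot\xi-Y\eta\cdot\eta\le-\kappa|\xi-\eta|^2+\epsilon(|\xi|^2+|\eta|^2)\quad\text{whenever }\xi-\eta\in\R e .
\end{equation}
Then $\kappa\le C\epsilon$, where $C$ depends only on $n$ and $\Gamma$.
\end{Lemma}

\begin{proof}
Put $X_1=X-\epsilon I$, $Y_1=Y+\epsilon I$ and $Q=I-2e\otimes e$. Then $X_1+2\epsilon I\in\overline\Gamma$ and $Y_1-2\epsilon I\notin\Gamma$. Taking $\xi=\eta$, $\xi=Q\eta$ and $(\xi,\eta)=(e,0)$ in \eqref{XY}, we obtain
\[
Y_1\ge X_1,\qquad Y_1\ge QX_1Q+4\kappa\,e\otimes e,\qquad X_1e\cdot e\le-\kappa .
\]
The matrix $Z=\frac12(X_1+QX_1Q)+2\epsilon I$ lies in $\overline\Gamma$, by convexity and invariance, and commutes with $Q$. In an orthonormal basis beginning with $e$ it is therefore diagonal, with entries $z=(z_1,\dots,z_n)$ and $z_1\le-\kappa+2\epsilon$. Also $Z+2\kappa\,e\otimes e-4\epsilon I\le Y_1-2\epsilon I$, so the matrix on the left is not in $\Gamma$.

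By separation there is a vector $a$, with $a_i\ge0$ and $\sum a_i=1$, such that
\[
a\cdot\lambda\ge0\ \text{ on the closure of }\tilde\Gamma,\qquad a\cdot z+2\kappa a_1\le4\epsilon .
\]
In particular $a_1\le2\epsilon/\kappa$ and $a\cdot z\le4\epsilon$.

By \eqref{type}, $z$ has at least $k$ nonnegative entries. Again by \eqref{type}, the vector with $1$ in $k$ of those places and $-1/\Lambda$ elsewhere lies in the closure of $\tilde\Gamma$. Hence there is an index $j$ with $z_j\ge0$ and $a_j\ge c:=1/(n+n\Lambda)$. If $\kappa\ge4\epsilon/c$, then $a_1\le c/2$ and $z_1\le-\kappa/2$. Interchanging $z_1$ and $z_j$ then gives
\[
0\le a\cdot z-(a_j-a_1)(z_j-z_1)\le4\epsilon-c\kappa/4 .
\]
So in either case $\kappa\le16\epsilon/c$.
\end{proof}

\subsection{Interior and boundary gradient estimates}

\begin{proof}[Proof of Theorem \ref{T3}]
During the proof we increase $\mu$ as needed, by amounts depending only on the quantities in the theorem.

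\emph{Step 1: reduction.} Under a $C^2$ change of variables $\tilde x=\psi(x)$ we have $D^2u=D\psi^\top D^2\tilde u\,D\psi+O(|D\tilde u|)$. So \eqref{dist} is preserved, with $\sigma$ replaced by $D\psi\,\sigma$, and \eqref{sig} and \eqref{G} are preserved as well. They are also preserved when $u(x)$ is replaced by $u(dx)$ with $0<d\le1$, and $G$ by $d\,G(dx,z,p/d)$.

We flatten the boundary if $y$ is close to it, and dilate by a small multiple of $R$. It then suffices to bound $|Du(y)|$ by a constant when $u$ is defined in $B_2(y)\cap\R^n_+$ and the boundary condition is imposed on $\{x_n=0\}$. In the interior case we translate so that $y_n>2$. In cases (ii) and (iii), \eqref{obl} holds. By Lemma \ref{cone} and Theorem \ref{Tb}, $u$ satisfies a $C^\alpha$ estimate in $\overline B_1(y)\cap\R^n_+$.

Let $x_0$ maximise $(1-|x-y|)|Du(x)|$ over this set, and put $d=(1-|x_0-y|)/2$. We may assume that the maximum is positive. Then $|Du|\le2|Du(x_0)|$ in $\overline B_d(x_0)\cap\R^n_+$, and $|Du(y)|\le2d|Du(x_0)|$. After a further dilation by $d$, it remains to bound $M=|Du(x_0)|$ in the following situation.

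Put $D=\overline B_1(x_0)\cap\R^n_+$ and $T=D\cap\{x_n=0\}$, and regard $\sigma$ as a function of $x$. From now on $x$ and $y$ denote variable points. In $D$ we have
\begin{equation}\label{a}
|Du|\le2M,\qquad |u(x)-u(y)|\le\mu|x-y|^\alpha .
\end{equation}
In $D\setminus T$ we have $|\sigma|,|\sigma^{-1}|\le\mu$ and
\begin{gather}
\dist(\sigma^\top D^2u\,\sigma,\partial\Gamma)\le\mu(1+M^2),\label{b}\\
|\sigma(x)-\sigma(y)|\le\mu\Big(|x-y|^\alpha+\frac{|Du(x)-Du(y)|}{|Du(x)|+|Du(y)|}\Big)^\gamma .\label{c}
\end{gather}
On $T$, either $|Du|\le\mu$, or else \eqref{obl} holds together with
\begin{equation}\label{d}
|D_nu(x)-D_nu(y)|\le\mu|D'u(x)-D'u(y)|+\mu(1+M)|x-y|^{\alpha\gamma},
\end{equation}
which follows from \eqref{G} and \eqref{a}.

Write $\sigma=UO$, with $O$ orthogonal and $U$ upper triangular with positive diagonal. The matrix $U/U_{nn}$ depends smoothly on $\sigma$, and $\Gamma$ is an invariant cone. So we may replace $\sigma$ by $U/U_{nn}$, and assume that
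\begin{equation}\label{row}
\text{the last row of }\sigma(x)\text{ is }(0,\dots,0,1).
\end{equation}

\emph{Step 2: the auxiliary function.} Put
\[
\theta=\alpha\gamma/3,\qquad \theta_0=\theta\gamma/2,\qquad \phi(t)=t-\tfrac18t^{1+\theta_0}.
\]
Then $1/2\le\phi'\le1$ on $[0,2]$. With $t=|x-y|$ and $L=\varepsilon M$, consider
\[
\Phi(x,y)=u(x)-u(y)-L\phi(t)-Lh(x,y)-|x-\bar x|^2
\]
on a set $\Sigma\subset D\times D$, in two cases.
\begin{itemize}
\item[(A)] The conditions \eqref{obl} and \eqref{d} hold on $T$. We take $\bar x\in T\cap\overline B_{1/2}(x_0)$, $\Sigma=\{x_n=y_n\}$, $\varepsilon=1/(32+32\mu)$ and $h=t^{1+\theta}e^{-x_n/t}$, with $h=0$ when $t=0$.
\item[(B)] We have $|Du|\le M/16$ on $T\cap\overline B_{1/2}(x_0)$. We take $\bar x=x_0$, $\Sigma=D\times D$, $\varepsilon=1/2$ and $h=0$.
\end{itemize}
In both cases $|Dh|\le Ct^\theta$ and $|D^2h|\le Ct^{\theta-1}$. We claim that $\Phi\le0$ on $\Sigma$ if $M$ is sufficiently large.

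Suppose that $\Phi$ has a positive maximum at $(x,y)$. Then $t>0$, and by \eqref{a},
\begin{equation}\label{small}
\tfrac12Lt+|x-\bar x|^2\le\mu t^\alpha .
\end{equation}
Thus $t$ and $|x-\bar x|$ are as small as we wish when $M$ is large. In particular $x,y\in B_{1/4}(\bar x)$. Put $\zeta=(x-y)/t$. In both cases we may move either point towards the other without leaving $\Sigma$. For large $M$ this gives
\begin{equation}\label{big}
Du(x)\cdot\zeta,\ Du(y)\cdot\zeta\ \ge\ L\phi'(t)-CLt^\theta-2|x-\bar x|\ \ge\ L/4 .
\end{equation}

We show next that $x,y\notin T$. In case (B) this follows from \eqref{big}, since $L/4=M/8$. In case (A), suppose that $x_n=y_n=0$. Translating both points tangentially, and then in the direction $e_n$, we obtain
\[
|D'u(x)-D'u(y)|=2|x-\bar x|\le Ct^{\alpha/2},\qquad D_nu(x)-D_nu(y)+Lt^\theta\le0 .
\]
By \eqref{d}, $Lt^\theta\le CLt^{\alpha\gamma/2}$. This is false for small $t$.

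Hence $x$ and $y$ are interior points, and we may translate them together in any direction. This gives $|Du(x)-Du(y)|\le CLt^\theta$. By \eqref{c} and \eqref{big},
\begin{equation}\label{sigdiff}
|\sigma(x)-\sigma(y)|\le Ct^{2\theta_0}.
\end{equation}
Let $X$ and $Y$ be the values of $\sigma^\top D^2u\,\sigma$ at $x$ and $y$, and let $e$ be the unit vector in the direction of $\sigma(x)^{-1}\zeta$. Given $\xi,\eta$ with $\xi-\eta\in\R e$, we vary $(x,y)$ in the direction $(\sigma(x)\xi,\sigma(y)\eta)$. The difference of these two vectors is
\[
v=\tau\zeta+(\sigma(x)-\sigma(y))\eta,\qquad |\tau|\ge|\xi-\eta|/\mu .
\]
In case (A) we have $\zeta_n=0$, so $v_n=0$ by \eqref{row}, and the variation stays in $\Sigma$. The second derivative test and \eqref{sigdiff} give
\begin{align*}
X\xi\cdot\xi-Y\eta\cdot\eta&\le L\phi''(v\cdot\zeta)^2+\frac{L\phi'}t|v-(v\cdot\zeta)\zeta|^2+C(1+Lt^{\theta-1})(|\xi|^2+|\eta|^2)\\
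&\le-cLt^{\theta_0-1}|\xi-\eta|^2+CLt^{2\theta_0-1}(|\xi|^2+|\eta|^2),
\end{align*}
where $c>0$ and we have used $\theta\ge2\theta_0$. By \eqref{b} and \eqref{small}, the distances of $X$ and $Y$ from $\partial\Gamma$ are at most
\[
CL^2\le CLt^{\alpha-1}\le CLt^{2\theta_0-1}.
\]
Lemma \ref{matrix} now yields $1\le Ct^{\theta_0}$, which is false for large $M$. This proves the claim.

\emph{Step 3: conclusion.} Suppose that $M$ is large. In case (A), put $x=\bar x$ and let $y\to\bar x$ in $T$. We obtain $|D'u(\bar x)|\le\varepsilon M$. By \eqref{obl},
\[
|Du(\bar x)|\le\mu+(1+\mu)\varepsilon M\le M/16 .
\]
So the hypothesis of case (B) is satisfied. It is satisfied trivially if $T$ is empty or $|Du|\le\mu$ on $T$. In particular $x_0\notin T$, and case (B) gives $u(x_0)-u(y)\le\frac12M|x_0-y|$ for all $y$ near $x_0$. This contradicts $|Du(x_0)|=M$. Hence $M\le C$.
\end{proof}

\section{Existence and applications}\label{S4}

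\subsection{Existence theorems}\label{S41}

We take $\sigma=I$ and recall the terminology of \cite{JT1}. The matrix $A$ is \emph{regular} if $D_{p_kp_l}A_{ij}\,\xi_i\xi_j\eta_k\eta_l\ge0$ for all orthogonal unit vectors $\xi,\eta$, and \emph{strictly regular} if the inequality is strict. An admissible \emph{subsolution} satisfies $\mathcal F[\underline u]\ge B(\cdot,\underline u,D\underline u)$ and $\mathcal G[\underline u]\ge0$. A \emph{supersolution} satisfies the opposite inequalities, the first only at points where it is admissible.

Let $P=I-\nu\otimes\nu$, and let $\mathrm{II}$ be the second fundamental form of $\partial\Omega$, positive for a ball. The boundary is \emph{uniformly $(\Gamma,A,G)$-convex} with respect to $[\underline u,\overline u]$ if
\[
\mathrm{II}+P(D_pA\cdot\nu)P+\tau\,\nu\otimes\nu\in\Gamma\quad\text{for some }\tau=\tau(x,z,p)>0,
\]
whenever $x\in\partial\Omega$, $\underline u(x)\le z\le\overline u(x)$ and $G(x,z,p)\ge0$.

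We use the following case of \cite[Theorem 1.2]{JT1}. Let $F,A,B,G,\Omega$ be as in Theorem \ref{T4}, with no growth or monotonicity assumed. Then each smooth admissible solution with $\underline u\le u\le\overline u$ satisfies $|D^2u|\le C$, where $C$ depends on the data and on $|u|_{1;\Omega}$.

\begin{proof}[Proof of Theorem \ref{T4}]
Put $f=\mathcal F[\underline u]-B(\cdot,\underline u,D\underline u)\ge0$. Following \cite{JT1}, consider for $0\le s\le1$ the problems
\begin{equation}\label{fam}
\mathcal F[u]=B(\cdot,u,Du)+(1-s)f\ \text{ in }\Omega,\qquad \mathcal G[u]=(1-s)\mathcal G[\underline u]\ \text{ on }\partial\Omega .
\end{equation}
The function $\underline u$ is a solution for $s=0$. The functions $\underline u$ and $\overline u$ are a subsolution and a supersolution for every $s$, and the convexity condition persists because $\mathcal G[\underline u]\ge0$. The comparison principle gives uniqueness and the bounds $\underline u\le u\le\overline u$; see \cite[Section 4.1]{JT1}.

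Conditions \eqref{nat} and \eqref{G} hold uniformly in $s$. So Theorem \ref{T3}(ii) bounds $Du$, and the result just quoted bounds $D^2u$. The matrices $D^2u-A$ then stay in a compact subset of $\Gamma_k$, and \cite[Theorem 1.1]{LT} gives a $C^{2,\alpha}(\overline\Omega)$ bound. The linearised problem is uniquely solvable by the monotonicity hypothesis. The method of continuity and the Schauder theory \cite{GT} complete the proof.
\end{proof}

For the Dirichlet problem, the structure conditions in \cite[Theorem 1.2]{JT2} can be replaced in the same way.

\begin{Theorem}
Let $F=F_{k,l}$, $0\le l<k\le n$, $\sigma=I$, and let $\partial\Omega$, $A=A(x,p)$ and $B=B(x,p)>0$ be smooth. Assume that $A$ is regular, $B$ is convex in $p$, and $A,B=O(|p|^2)$. Suppose that \eqref{eq} has an admissible subsolution $\underline u$ and a supersolution $\overline u$ in $C^\infty(\overline\Omega)$. Then it has a unique admissible solution $u\in C^\infty(\overline\Omega)$ with $u=\underline u$ on $\partial\Omega$.
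\end{Theorem}

\begin{proof}
We use the equations in \eqref{fam} with the boundary condition $u=\underline u$. By comparison, $\underline u\le u\le\overline u+C$. Since $\Gamma_k\subset\Gamma_1$, we have $\Delta u\ge-C(1+|Du|^2)$, and so $\Delta e^{Cu}\ge-C'$. Comparison with a solution of Poisson's equation bounds $D_\nu u$ from above, while $D_\nu u\ge D_\nu\underline u$. Theorem \ref{T3}(iii) then bounds $Du$ in $\Omega$. By \cite[Theorem 1.1]{JT2}, for regular $A$, $B$ convex in $p$, and an admissible subsolution with the given boundary values, $|D^2u|$ is bounded in terms of the data and $|u|_{1;\Omega}$. We conclude by the global $C^{2,\alpha}$ estimate for concave equations and the method of continuity \cite[Chapter 17]{GT}.
\end{proof}

\subsection{Examples}\label{S42}

\emph{Nonconvex operators.} Consider the equation
\[
\sum_{i=k}^na_i(x)\lambda_i(D^2u)=f(x),
\]
with $f$ bounded, $0\le a_i\le\mu$ and $a_k,a_n\ge1/\mu$. Its solutions satisfy \eqref{class} with $\Lambda=n\mu^2$, so Theorem \ref{T1} applies with no continuity of the weights. For constant weights, H\"older estimates when $k=1$ are in \cite{FV}, and Lipschitz estimates are in \cite{IntLip}.

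\medskip
\emph{The growth conditions.} As in the uniformly elliptic case, the exponent $2$ in \eqref{nat} cannot be increased. Let $q>2$, and let $d_j\ge0$ be smooth functions on $[-1,1]$ which vanish on $[0,1/j]$ and satisfy $|d_j'|\le1$ and $d_j(s)\ge\frac12(|s|-2/j)$. Define $u_j=u_j(x_1)$ by
\[
u_j(0)=0,\qquad u_j'=(j^{1-q}+d_j)^{-1/(q-1)} .
\]
These functions are uniformly bounded, $|u_j''|\le|u_j'|^q$, and $u_j(1/j)=1$. They solve \eqref{eq} with $\sigma=I$, $B=F(I)$ and
\[
A=\big(D^2u_j(x)-I\big)\frac{1+|p|^q}{1+|Du_j(x)|^q}.
\]
So for $A=O(|p|^q)$ there is no estimate of the modulus of continuity, whatever the cone.

\medskip
\emph{The exponent $n$.} Let $k<n$ and $1\le q<n$, and choose $0<\epsilon<\min\{1/n,\,n/q-1\}$. For small $\rho$, let $\chi$ be the continuous function equal to $1$ on $[0,\rho]$, to $-\epsilon$ on $[2\rho,1]$ and to $-2$ on $[2,\infty)$, and linear in between. Define $U_\rho$ by $sU_\rho''=\chi U_\rho'$, $U_\rho(0)=0$ and $U_\rho'(1)=1$. The functions $u=U_\rho(|x|)$ are $C^2$ and uniformly bounded, $U_\rho(1)\ge1/2$, and $D^2u$ has eigenvalues proportional to $(1,\dots,1,\chi)$.

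For $|x|>2\rho$, let $\sigma$ stretch the radial direction so that $\sigma^\top D^2u\,\sigma\in\partial\Gamma_k$. The norms of $\sigma$ and $\sigma^{-1}$ are bounded in terms of $n$ and $\epsilon$. For $|x|\le2\rho$, take $\sigma=I$. Then $f=F_k[\sigma^\top D^2u\,\sigma]$ satisfies $\|f\|_{L^q}\le C\rho^{n/q-1-\epsilon}$. The functions $U_{\rho_j}(j|x|)$ are not equicontinuous, although their right hand sides tend to zero in $L^q$ if $\rho_j\to0$ fast enough. Thus in Theorem \ref{T2} the space $L^n$ cannot be replaced by any $L^q$ with $q<n$ independent of $\mu$.

\subsection{Final remarks}

The constants in Lemma \ref{meet} come from a compactness argument, and it would be useful to have an explicit lower bound for $\alpha$. Convexity and orthogonal invariance of $\Gamma$ enter the H\"older estimates only through \eqref{type}, whereas Lemma \ref{matrix} uses both. We do not know whether Theorem \ref{T3} holds for a wider class of cones satisfying \eqref{type}. Its conclusion cannot be improved to a modulus of continuity for $Du$ when $k\ge2$: a smooth convex function of $x_1$, with arbitrarily large second derivative, solves $F_k[D^2u+\epsilon I]=B$ with $B$ bounded once $\epsilon>0$ is small enough.

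\end{document}
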